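\documentclass[10pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\HH{\mathbb{H}}
\def\SS{\mathbb{S}}

\newcommand{\Qb}{{\overline{\mathbb Q}}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\MT}{{\rm MT}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\rB}{{\rm B}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\vb}{\overline{\rm vol}}
\newcommand{\ori}{\operatorname{or}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\GL}{\operatorname{GL}}
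\newcommand{\ch}{\operatorname{ch}}
\newcommand{\lra}{\longrightarrow}

\title[Volume and scissors congruence]{Volume and scissors congruence of \\ non-Euclidean polytopes with algebraic vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hilbert's third problem concerns the possibility of cutting two polytopes of equal volume into pairwise congruent pieces. We study it for spherical and hyperbolic polytopes whose vertices have algebraic coordinates, and show that for these polytopes the volume alone determines the scissors congruence class up to torsion.

Thus two such polytopes $P$ and $P'$, of any dimension, have the same volume if and only if, for some $N\geq 1$, $N$ copies of $P$ can be cut up and reassembled into $N$ copies of $P'$. In dimension three one may take $N=1$. In particular, closed hyperbolic $3$-manifolds of equal volume are scissors congruent. More generally, all linear relations with algebraic coefficients between volumes of such polytopes in a given space come from dissections.

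The transcendence input is the period conjecture for mixed Tate motives over number fields, a proof of which was announced in December 2026. Our main results depend on it.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

We write $\Qb$ for the field of complex algebraic numbers, and $k$ for the real closed field $\Qb\cap\R$.

Two polytopes are \emph{scissors congruent} if one can be cut into finitely many polytopes which, after being moved by isometries, make up the other. They then have the same volume. Dehn showed that the converse fails for a cube and a regular tetrahedron, and these may both be chosen with vertices in $k^3$.

Dehn's invariant also provides counterexamples in spherical and in hyperbolic space. We shall see that there, in contrast with the Euclidean case, the vertices in such a counterexample cannot all be algebraic. The volume of a non-Euclidean polytope with algebraic vertices is a period, and the Dehn invariant can be read from the Galois conjugates of this period. When the Dehn invariant vanishes, the volume is a regulator, and it detects what remains of the scissors congruence class.

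\section{Introduction}

\subsection{Hilbert's third problem for algebraic polytopes}

\subsubsection{Polytopes and scissors congruence groups}\label{notation}

By a \emph{space of rank $n\geq 1$} we mean a $k$-vector space $V$ of dimension $n$, with a quadratic form $q$ of one of the following two types.
\begin{itemize}
\item \emph{Spherical type}: $q$ is positive definite. We put $\eta=1$, and $X(V)$ is the unit sphere of $V_\R$.
\item \emph{Hyperbolic type}: $q$ has signature $(n-1,1)$. We put $\eta=-1$, and $X(V)$ is a chosen sheet of the hyperboloid $\{q=-1\}$ in $V_\R$.
\end{itemize}
So $X(V)$ is $\SS^{n-1}$ or $\HH^{n-1}$. When $n=1$ it carries the counting measure. We denote by $G(V)$ the group of $k$-linear isometries of $V$ that preserve $X(V)$. Two spaces of the same type and rank are isometric.

An \emph{algebraic simplex} is the geodesic simplex spanned by $n$ linearly independent points of $X(V)\cap V$. An \emph{algebraic polytope} is a finite union of algebraic simplices with disjoint interiors. The group $\cP(X)$, for $X=X(V)$, is generated by symbols $[P]$ indexed by the algebraic polytopes, subject to the relations $[P\cup P']=[P]+[P']$ when $P$ and $P'$ have disjoint interiors, and $[gP]=[P]$ for $g\in G(V)$. The volume is a homomorphism $\cP(X)\to\R$.

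Let $\sigma$ be an algebraic simplex with vertices $v_1,\dots,v_n$. For a non-empty subset $I$ of $\{1,\dots,n\}$, we write $V_I$ for the span of $(v_i)_{i\in I}$ and $\sigma_I$ for the corresponding face. The space $V_I$ has the type of $V$, and $V_I^\perp$ is positive definite. The orthogonal projections of the other vertices span a spherical simplex in $V_I^\perp$. This is the \emph{interior angle} of $\sigma$ along $\sigma_I$, and we denote it by $\sigma/\sigma_I$. By convention $\vol(\sigma/\sigma)=1$. The \emph{Dehn invariants} of $\sigma$ are the sums
$$\sum_{|I|=a}[\sigma_I]\otimes[\sigma/\sigma_I],\qquad 0<a<n,$$
taken in groups that are described in Section \ref{secDehn}.

\subsubsection{Earlier work}

The non-Euclidean form of Hilbert's problem asks whether the volume and the Dehn invariants together determine the scissors congruence class (\cite{Sah79}, \cite{Dupont01}). It is open for $\SS^3$ and $\HH^3$. In this dimension, the exact sequences of Dupont and Sah (\cite{DupontSah82}) reduce the case of algebraic vertices to the injectivity of the dilogarithm regulator on $K_3(\Qb)$. See \cite{Neumann98} for the relation with hyperbolic $3$-manifolds.

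In dimension $2m-1$, Goncharov (\cite{Goncharov99}) attached a mixed Tate motive to an algebraic simplex, and showed that the Dehn invariant corresponds to the motivic coproduct. He obtained in this way a map from the kernel of the Dehn invariant to $K_{2m-1}(\Qb)\otimes\Q$, and his conjectures predict that it is injective. Cathelineau (\cite{Cathelineau03}) and Campbell and Zakharevich (\cite{CZ24}) related Dehn invariants to the homology of orthogonal groups with twisted coefficients.

In December 2026, a proof of Grothendieck's period conjecture for mixed Tate motives over number fields was announced by Goel (\cite{Goel26}), following the period theorem of OpenAI (\cite{OpenAI26}); see also the account in \cite{Xiang26}. We state it as Theorem \ref{period}. It converts an equality of volumes into an identity between motivic periods. Our task is to pass from such an identity to a dissection.

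\subsubsection{The main theorem}

\begin{theorem}\label{main}
Let $X$ be $\SS^d$ or $\HH^d$, with $d\geq 1$. Granting Theorem \ref{period}, the following assertions hold.
\begin{enumerate}
\item The $\Qb$-linear map $\vol:\cP(X)\otimes_\Z\Qb\lra\C$ is injective.
\item Two algebraic polytopes $P$ and $P'$ in $X$ have the same volume if and only if, for some integer $N\geq1$, the disjoint union of $N$ copies of $P$ is scissors congruent to the disjoint union of $N$ copies of $P'$. If $d\leq 3$, one may take $N=1$.
\end{enumerate}
\end{theorem}

No hypothesis is made on Dehn invariants: their equality is part of the conclusion.

Three limitations should be kept in mind. First, the preprints \cite{OpenAI26} and \cite{Goel26} have not been refereed, and we have not checked their proofs. Theorem \ref{period} is the only unpublished result we use, and the reader may regard it as a hypothesis. Second, we cannot remove the integer $N$ in general, since we have no control of the torsion in the scissors congruence groups of high dimension. Third, we prove nothing about polytopes with transcendental vertices.

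\subsection{Summary of the consequences}\label{consequences}

The following statements are derived from Theorem \ref{main} and its proof in \ref{proofcons}.

{\bf 1.} \emph{Hyperbolic manifolds.} Two closed hyperbolic $3$-manifolds of equal volume have scissors congruent fundamental polytopes. In higher dimension this holds after taking $N$ copies of each.

{\bf 2.} \emph{Rational simplices.} Cheeger and Simons (\cite{CheegerSimons85}) asked when a simplex $\sigma$ in $\SS^d$ with dihedral angles in $\pi\Q$ has a rational volume ratio $\vol(\sigma)/\vol(\SS^d)$. This happens exactly when some number of copies of $\sigma$ can be reassembled into whole spheres. In every other case the ratio is transcendental.

{\bf 3.} \emph{Polynomial relations.} The orthogonal join makes $\Qb\oplus\bigoplus_{m\geq1}\cP(\SS^{2m-1})\otimes\Qb$ into a $\Qb$-algebra. The map which is $\frac{(m-1)!}{2}\vol$ in degree $m$ embeds this algebra into $\C$. So all algebraic relations between volumes of odd-dimensional algebraic spherical polytopes come from joins and dissections.

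{\bf 4.} \emph{Decidability.} There is an algorithm which decides whether two algebraic polytopes in $\SS^d$, or in $\HH^d$, have the same volume.

\subsection{Plan of the article}

Section \ref{secPeriod} states the transcendence theorem, and draws from it an action of the motivic Galois group on a ring of complex numbers.

In Section \ref{secSimplex}, we compute the conjugates of the volume of a simplex under this action. The result is a numerical form of Goncharov's coproduct formula, valid in every dimension and in both geometries. Since the group acts on numbers, it can be proved by computing a few integrals.

In Section \ref{secDehn}, we show that a class whose Dehn invariants vanish comes from the homology of $G(V)$. This section uses no transcendence. It combines the flag complexes of \cite{Dupont01}, \cite{Cathelineau03} and \cite{CZ24} with a theorem of Borel and Yang.

In Section \ref{secReg}, we express the volume of such a class as a regulator, and complete the proofs by induction on the dimension.

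\section{The period conjecture for mixed Tate motives}\label{secPeriod}

\subsection{Mixed Tate motives and their periods}

We refer to \cite{DeligneGoncharov05}, Sections 1 and 2, for the facts recalled here, and to \cite{Huber00} for the realization functors.

Let $\MT(\Qb)$ be the Tannakian category of mixed Tate motives with rational coefficients over $\Qb$. It is the union of the corresponding categories over number fields. An object $M$ has a de Rham realization $M_\dR$, which is a $\Qb$-vector space, and a Betti realization $M_\rB$, which is a $\Q$-vector space. The comparison isomorphism defines the \emph{periods}
$$\langle\alpha,\gamma\rangle\in\C,\qquad \alpha\in M_\dR,\quad\gamma\in M_\rB^\vee.$$
They form a $\Qb$-subalgebra $\cR$ of $\C$. The periods of motives with non-negative weights form a subalgebra $\cR^+$, which contains the period $2\pi i$ of $\Q(-1)$.

Let $\cG$ be the affine group scheme over $\Qb$ of tensor automorphisms of the functor $M\mapsto M_\dR$, and let $\chi$ be the character by which it acts on $\Q(-1)_\dR$. The space $M_\dR$ is graded, its part of degree $p$ being $F^p\cap W_{2p}$. This grading defines a cocharacter of $\cG$.

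\subsection{The Galois action on periods}

\begin{theorem}[announced in \cite{Goel26}; see also \cite{OpenAI26}]\label{period}
The comparison isomorphism is a generic point of the $\cG$-torsor of tensor isomorphisms between $M\mapsto M_\dR$ and $M\mapsto M_\rB\otimes\Qb$. That is, evaluation at this point maps the affine algebra of the torsor isomorphically onto $\cR$.
\end{theorem}

We grant this theorem in the rest of this section and in Sections \ref{secSimplex} and \ref{secReg}. It shows that the formula
\begin{equation}\label{action}
g\langle\alpha,\gamma\rangle=\langle g\alpha,\gamma\rangle
\end{equation}
defines an action of $\cG(\Qb)$ on $\cR$ by automorphisms of $\Qb$-algebras. In particular $g\pi=\chi(g)\pi$.

The subalgebra $\cR^+$ is stable, hence graded:
$$\cR^+=\bigoplus_{p\geq0}\cR^+_p.$$
If $M$ has non-negative weights, the part of degree $0$ of $M_\dR$ is the realization of $W_0M$, which is a sum of copies of $\Q(0)$. Therefore $\cR_0^+=\Qb$. We let $\varepsilon:\cR^+\to\Qb$ be the projection onto degree $0$, and we put
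$$\cJ=\{x\in\cR^+\mid \varepsilon(gx)=0\text{ for all }g\in\cG(\Qb)\}.$$
This is an ideal of $\cR^+$ which contains $\pi$. It is stable under $\cG(\Qb)$, hence graded. The quotient by $\cJ$ is a version of Brown's projection from motivic periods to de Rham periods (\cite{Brown17}).

\subsection{Regulators}

For $m\geq1$, one has
$$K_{2m-1}(\Qb)\otimes\Q=\Ext^1_{\MT(\Qb)}(\Q(-m),\Q(0)).$$
Let $0\to\Q(0)\to E\to\Q(-m)\to0$ be the extension defined by a class $\kappa$. Let $e_0\in E_\dR$ be the generator of $\Q(0)_\dR$, let $e_m$ be the lift of degree $m$ of the generator of $\Q(-m)_\dR$, and let $\gamma\in E_\rB^\vee$ satisfy $\langle e_0,\gamma\rangle=1$. The period $\langle e_m,\gamma\rangle\in\cR^+$ is well defined modulo $(2\pi i)^m\Q$. Its class
$$r_m(\kappa)\in\C/(2\pi i)^m\Q$$
is Beilinson's regulator of $\kappa$, up to a non-zero rational factor which will play no role.

\begin{lemma}\label{reginj}
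The $\Qb$-linear map $K_{2m-1}(\Qb)\otimes\Qb\to\cR^+/\cJ$ induced by $r_m$ is injective.
\end{lemma}

\begin{proof}
Write $ge_m=\chi(g)^me_m+b_\kappa(g)e_0$. Then $\varepsilon(g\langle e_m,\gamma\rangle)=b_\kappa(g)$. Moreover $\chi^{-m}b_\kappa$ is a cocycle representing $\kappa$ in
$$H^1(\cG,\chi^{-m})=\Ext^1_{\MT(\Qb)}(\Q(-m),\Q(0))\otimes\Qb.$$
If $\sum\kappa_j\otimes a_j$ is in the kernel, then $\sum a_jb_{\kappa_j}$ vanishes identically, and so $\sum\kappa_j\otimes a_j=0$.
\end{proof}

\section{The conjugates of the volume of a simplex}\label{secSimplex}

In this section, $\sigma$ is an algebraic simplex with vertices $v_1,\dots,v_n$, in a space $V$ of either type.

\subsection{The motive of a simplex}

We use an affine variant of the motive of \cite{Goncharov99}. Let $A$ be the affine space $V\otimes\Qb$, with coordinates $x_1,\dots,x_n$ in the basis $(v_i)$. Let $Q$ be the quadric $\{q=\eta\}$ and $H$ the divisor $\{x_1\cdots x_n=0\}$. We consider
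$$M=H^n(A,Q\cup H).$$
For $I\subset\{1,\dots,n\}$, possibly empty, put $A_I=V_I\otimes\Qb$ and $Q_I=Q\cap A_I$. Let $\omega_I$ be the volume form that $q$ defines on $V_I$. It is a multiple of $\bigwedge_{i\in I}dx_i$ by a positive element of $k$, and $\omega_\emptyset=1$.

The cohomology of $(A,Q\cup H)$ is computed by the total complex formed from the pairs $(A_I,Q_I)$, the pair of index $I$ being shifted by $n-|I|$. For reasons of dimension, $\omega_I$ is closed and restricts to zero on $Q_I$ and on the smaller coordinate subspaces. It therefore defines a class $e_I\in M_\dR$. We write $e$ for $e_{\{1,\dots,n\}}$.

\begin{lemma}\label{basis}
The motive $M$ is mixed Tate, with weights between $0$ and $2\lfloor n/2\rfloor$, and the $e_I$ form a basis of $M_\dR$. The automorphism $-1$ of $A$ multiplies $e_I$ by $(-1)^{|I|}$.
\end{lemma}

\begin{proof}
For $I\neq\emptyset$, the form $q$ is non-degenerate on $V_I$. So $Q_I$ is a smooth affine quadric, with the homotopy type of a sphere of dimension $|I|-1$, and the motive of the pair $(A_I,Q_I)$ is $\Q(-\lfloor|I|/2\rfloor)$, placed in degree $|I|$. This last assertion also holds for $I=\emptyset$. The de Rham realization of this motive is spanned by $\omega_I$, since $\omega_I$ has non-zero integral over the unit ball of a real form of $V_I\otimes\C$ on which $\eta q$ is positive definite. All these motives contribute in total degree $n$, and $M$ is an iterated extension of them. The last assertion of the lemma is clear.
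\end{proof}

The pairing of $e_I$ with a relative cycle is the integral of $\omega_I$ over the iterated boundary of the cycle in $A_I$, up to a sign depending only on $n$ and $I$. Consider the cone
$$\gamma=\{tx\mid 0\leq t\leq1,\ x\in\sigma\},$$
oriented by the basis $(v_i)$. For $I\neq\emptyset$, we have
\begin{equation}\label{cone}
\langle e,\gamma\rangle=\frac{\vol(\sigma)}{n},\qquad \langle e_I,\gamma\rangle=\pm\frac{\vol(\sigma_I)}{|I|},\qquad\langle e_\emptyset,\gamma\rangle=\pm1.
\end{equation}
In particular $\vol(\sigma)\in\cR^+$.

\begin{lemma}\label{even}
If $n=2m$, then $\vol(\sigma)\in\cR^+_m$. In particular $\varepsilon(\vol(\sigma))=0$.
\end{lemma}

\begin{proof}
It suffices to show that $e\in F^mM_\dR$. Since $A$ and $H$ are contractible, $M$ is isomorphic to $H^{n-1}(Q,Q\cap H)$. Under this isomorphism, $e$ corresponds to a multiple of the restriction to $Q$ of
$$\Omega=\sum_i(-1)^{i-1}x_i\,dx_1\wedge\cdots\wedge\widehat{dx_i}\wedge\cdots\wedge dx_n.$$
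Up to sign, this restriction is the pull-back of the form $\Omega/q^m$ on $\PP^{n-1}\setminus\{q=0\}$.

The smooth quadric $\{q=0\}$ and the coordinate hyperplanes form a divisor with normal crossings in $\PP^{n-1}$, because all the $V_I$ are non-degenerate. The comparison between the Hodge filtration and the filtration by the order of the pole (\cite{Deligne71}, 3.1.11) is a local statement, and applies equally to cohomology relative to these hyperplanes. It shows that a form of top degree $n-1$, with a pole of order $m$ along the quadric, defines a class in $F^{n-m}=F^m$.
\end{proof}

\subsection{Faces and angles}

\begin{proposition}\label{conjugates}
There are non-zero rational numbers $\rho_{n,a}$, depending only on $n$, $a$ and the type of $V$, with $\rho_{n,n}=1$, such that for every $g\in\cG(\Qb)$,
\begin{equation}\label{formula}
g\vol(\sigma)=c+\sum_{\substack{0<a\leq n\\ a\equiv n\ (2)}}\rho_{n,a}\,\chi(g)^{\lfloor a/2\rfloor}\sum_{|I|=a}\varepsilon\bigl(g\vol(\sigma/\sigma_I)\bigr)\vol(\sigma_I).
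\end{equation}
Here $c$ is an algebraic number depending on $g$ and $\sigma$, and $c=0$ when $n$ is odd.
\end{proposition}

\begin{proof}
Write $ge=\sum_Ic_Ie_I$. Since $g$ commutes with the automorphism $-1$ of $M$, only subsets with $|I|\equiv n \pmod 2$ occur. By (\ref{action}) and (\ref{cone}),
\begin{equation}\label{expand}
g\vol(\sigma)=n\sum_Ic_I\langle e_I,\gamma\rangle.
\end{equation}
The empty set contributes the term $c$. For the full set we have $c_I=\chi(g)^{\lfloor n/2\rfloor}$, as one sees in the quotient $H^n(A,Q)$ of $M$.

It remains to compute the term indexed by a subset $J$ of cardinality $a$, where $0<a<n$ and $n-a$ is even. The lines $\Qb e_I$ and the tensor $e\otimes\gamma$ do not depend on the numbering of the vertices. Neither does this term, and so we may assume that $J=\{1,\dots,a\}$.

We isolate $c_J$ by means of a second cycle. Put $W=V_J^\perp$. In the spherical case, let $\iota=1$ and $U=V_J\otimes\R$. In the hyperbolic case, let $\iota=i$ and
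$$U=\R v_1\oplus i\,(v_1^\perp\cap V_J)_\R\subset V_J\otimes\C.$$
In both cases, $\eta q$ is positive definite on the real form $U\oplus\iota W_\R$ of $V\otimes\C$. Let
$$\lambda=\{u+\iota w\mid u\in U,\ w\in W_\R,\ \eta q(u+\iota w)\leq1,\ x_j(w)\geq0\text{ for }j>a\}.$$
We orient $\lambda$ by an orientation of $U$, followed by the coordinates $x_{a+1}(w),\dots,x_n(w)$. The inequalities $x_j(w)\geq0$ define the cone over $\sigma/\sigma_J$.

The boundary of $\lambda$ lies in $Q$ and in the hyperplanes $\{x_j=0\}$ with $j>a$. Hence $\langle e_I,\lambda\rangle=0$ unless $I\supset J$. If $I\supset J$, the iterated boundary of $\lambda$ in $A_I$ is the chain defined in the same way from $\sigma_I$. On this chain, $\omega_I$ is $\zeta\iota^{|I|-a}$ times the Euclidean volume form of $\eta q$, where $\zeta$ is a fourth root of unity independent of $I$.

Let $\beta_j$ be the volume of the unit ball of $\R^j$. It is a rational multiple of $\pi^{\lfloor j/2\rfloor}$. The Euclidean volume of our chain is $\beta_a$ if $I=J$, and it is
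$$\beta_{a+2j}\,\frac{\vol(\sigma_I/\sigma_J)}{\vol(\SS^{2j-1})}$$
if $|I|=a+2j$ with $j\geq1$. Since $\vol(\SS^{2j-1})$ is a rational multiple of $\pi^j$, we obtain
$$\langle e_I,\lambda\rangle=\zeta\,\beta_a\,s_I\vol(\sigma_I/\sigma_J)$$
whenever $I\supset J$ and $|I|-a$ is even. Here $s_I$ is a non-zero rational number which depends only on $n$, $a$, $I$ and $\eta$. We write $s$ for $s_{\{1,\dots,n\}}$.

Now $g\langle e,\lambda\rangle=\sum_Ic_I\langle e_I,\lambda\rangle$, and $g\beta_a=\chi(g)^{\lfloor a/2\rfloor}\beta_a$. Dividing by $\zeta\beta_a$, we get the following identity in $\cR^+$:
$$s\,\chi(g)^{\lfloor a/2\rfloor}\,g\vol(\sigma/\sigma_J)=\sum_{I\supset J}c_I\,s_I\vol(\sigma_I/\sigma_J).$$
Apply $\varepsilon$. By Lemma \ref{even}, only the term $I=J$ remains on the right. Thus
$$c_J=\frac{s}{s_J}\,\chi(g)^{\lfloor a/2\rfloor}\,\varepsilon\bigl(g\vol(\sigma/\sigma_J)\bigr).$$
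Together with (\ref{cone}) and (\ref{expand}), this proves the proposition.
\end{proof}

For example, a hyperbolic triangle with angles $\theta_1,\theta_2,\theta_3$ has area $\pi-\sum\theta_j$, and $g\theta_j=\chi(g)\theta_j+\varepsilon(g\theta_j)$. This gives (\ref{formula}) with $\rho_{3,1}=-1$.

\begin{corollary}\label{homogeneous}
For every $n$, the volume of $\sigma$ belongs to $\cR^+_{\lfloor n/2\rfloor}$.
\end{corollary}

\begin{proof}
By Lemma \ref{even}, we may assume that $n$ is odd. Take for $g$ the value at $t\in\Qb^\times$ of the cocharacter that defines the grading. The angles $\sigma/\sigma_I$ that occur in (\ref{formula}) have even rank, so $\varepsilon(g\vol(\sigma/\sigma_I))=0$ when $|I|<n$. Hence $g\vol(\sigma)=t^{\lfloor n/2\rfloor}\vol(\sigma)$.
\end{proof}

\section{Dehn invariants and the homology of orthogonal groups}\label{secDehn}

In this section, chains and homology groups have rational coefficients unless otherwise stated, and the groups $G(V)$ are discrete.

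\subsection{Configurations and flags}

The constructions of this paragraph are classical over $\R$ (\cite{Dupont01}, Chapters 2 and 3). We go through them because we need them over $k$.

\subsubsection{The groups $P(V)$}

Let $V$ be a space of rank $n$. Let $L(V)$ be the set of all lines in $V$ in the spherical case, and the set of negative lines in the hyperbolic case. A subspace is \emph{admissible} if it is spanned by a non-empty subset of $L(V)$. It then has the type of $V$, and its orthogonal complement is positive definite.

Let $C_\bullet(V)$ be the complex which has as a basis in degree $j$ the $(j+1)$-tuples of elements of $L(V)$. It is a resolution of $\Q$. Let $\overline C_\bullet(V)$ be its quotient by the tuples that do not span $V$. This quotient vanishes in degrees less than $n-1$. Let $\ori(V)$ be the orientation line of $V$, on which $G(V)$ acts by the determinant. We put
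$$T(V)=H_{n-1}(\overline C_\bullet(V)),\qquad P(V)=H_0(G(V),T(V)\otimes\ori(V)).$$
Up to canonical isomorphism, $P(V)$ depends only on the type and the rank of $V$. An algebraic simplex $\sigma$ has a class $[\sigma]\in P(V)$, defined by the lines through its vertices and the orientation that these vertices determine. These classes span $P(V)$.

If $V$ is spherical of odd rank, then $-1$ fixes all lines and reverses the orientation. So $P(V)=0$ in this case.

The suspension, or orthogonal join with $\SS^0$, defines a homomorphism $\Sigma:\cP(\SS^{n-2})\to\cP(\SS^{n-1})$. It multiplies volumes by $\vol(\SS^{n-1})/\vol(\SS^{n-2})$.

\begin{lemma}\label{toP}
The rule $[\sigma]\mapsto[\sigma]$ defines a surjective linear map from $P(V)$ to $\cP(\HH^{n-1})\otimes\Q$ in the hyperbolic case, and to $(\cP(\SS^{n-1})/\operatorname{im}\Sigma)\otimes\Q$ in the spherical case with $n\geq2$.
\end{lemma}

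\begin{proof}
Fix an orientation of $V$. Given $n$ independent lines, choose a point of $X(V)$ on each of them, and take the class of the resulting simplex, with the sign of its orientation. In the spherical case, replacing one point by its opposite changes the sign, and the two simplices together form a suspension. So the result does not depend on the choices.

Given $n+1$ lines, we may choose the points in an open half-space of $V_\R$. Central projection then takes us to an affine space of dimension $n-1$. There, the alternating sum of the signed indicator functions of the $n+1$ simplices vanishes outside the hyperplanes spanned by the points. Cutting along these hyperplanes shows that boundaries are sent to zero. The invariance under $G(V)$ and the surjectivity are clear.
\end{proof}

We write
$$H_j(V)=H_j(G(V),\ori(V)).$$
A chain map from a free resolution of $\Q$ to $C_\bullet(V)$, followed by the projection onto $\overline C_\bullet(V)$, induces a linear map
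$$\theta:H_{n-1}(V)\lra P(V).$$
For any $l\in L(V)$, it is given on homogeneous chains by $(g_1,\dots,g_n)\mapsto(g_1l,\dots,g_nl)$.

\subsubsection{The flag complex}

For $1\leq r\leq n$, let $B_r(V)$ have as a basis the flags
$$U_1\subsetneq\cdots\subsetneq U_r=V$$
of admissible subspaces. The differential of a flag is the sum, for $1\leq i<r$, of $(-1)^i$ times the flag with $U_i$ omitted. Note that $B_1(V)=\Q$ is a subcomplex.

\begin{lemma}\label{flags}
The homology of $B_\bullet(V)$ is concentrated in degree $n$, where it is isomorphic to $T(V)$. Up to a sign depending only on $n$, this isomorphism sends a tuple of independent lines $(l_1,\dots,l_n)$ to
\begin{equation}\label{apartment}
\sum_{\tau\in\mathfrak S_n}\sgn(\tau)\,\bigl(l_{\tau(1)}\subset l_{\tau(1)}+l_{\tau(2)}\subset\cdots\subset V\bigr).
\end{equation}
Consequently $P(V)$ is the hyperhomology group $H_n(G(V),B_\bullet(V)\otimes\ori(V))$, and the inclusion of $B_1(V)$ induces $\pm\theta$.
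\end{lemma}

\begin{proof}
Consider the double complex
$$K_{r,j}=\bigoplus_{U_1\subsetneq\cdots\subsetneq U_r=V}C_j(U_1).$$
Each $C_\bullet(U_1)$ is a resolution of $\Q$, so the augmentation $K\to B_\bullet(V)$ is a quasi-isomorphism.

On the other hand, fix a tuple of lines, with span $U$. If $U\neq V$, the flags such that $U\subset U_1$ form the augmented chain complex of an ordered set with a least element, which is acyclic. If $U=V$, there is only the flag with $r=1$. So the projection of $K$ onto $\overline C_\bullet(V)$, shifted up by one degree, is also a quasi-isomorphism.

The first complex vanishes in degrees greater than $n$, and the second in degrees less than $n$. This proves the first assertion. Restricting both maps to $K_{1,\bullet}=C_\bullet(V)$ gives the assertion about $\theta$.

Finally, the same argument applies with integer coefficients when $L(V)$ is replaced by $\{l_1,\dots,l_n\}$. In that case the two homology groups are infinite cyclic, generated by $(l_1,\dots,l_n)$ and by (\ref{apartment}). The formula follows by functoriality.
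\end{proof}

\subsubsection{Dehn invariants}

Let $0<a<n$. We define a map
$$\delta_a:B_\bullet(V)\lra B^{(a)}_\bullet:=\bigoplus_{U}B_\bullet(U)\otimes B_\bullet(U^\perp),$$
where $U$ runs over the admissible subspaces of dimension $a$. A flag with no member of dimension $a$ is sent to $0$. A flag which has such a member $U$ is sent to the tensor product of the flags that it induces on $U$ and on $V/U=U^\perp$. This is an equivariant chain map.

By Witt's theorem, $G(V)$ permutes the subspaces $U$ transitively, with stabilizer $G(U)\times G(U^\perp)$. Shapiro's lemma and Lemma \ref{flags} therefore give a map $P(V)\to P(U)\otimes P(U^\perp)$. In (\ref{apartment}), group the permutations according to the set $I=\tau(\{1,\dots,a\})$. The sign of the shuffle defined by $I$ cancels against the same sign in $\ori(V)=\ori(V_I)\otimes\ori(V_I^\perp)$. So, up to an overall sign, our map is the Dehn invariant
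\begin{equation}\label{Dehn}
D_a:P(V)\lra P(U)\otimes P(U^\perp),\qquad[\sigma]\longmapsto\sum_{|I|=a}[\sigma_I]\otimes[\sigma/\sigma_I].
\end{equation}

\subsection{Homology in low degrees}\label{lowdegree}

\begin{theorem}[Borel--Yang, \cite{BorelYang94}, Theorem 2.1]\label{BY}
Let $\mathbf G$ be a simply connected semisimple group over a number field $F$. The restriction map from the continuous cohomology $H^\bullet_{\rm ct}(\mathbf G(F\otimes\R),\R)$ to the cohomology $H^\bullet(\mathbf G(F),\R)$ of the discrete group $\mathbf G(F)$ is an isomorphism.
\end{theorem}

The essential case is that of absolutely almost simple groups. The others follow by taking restrictions of scalars and products.

Let $V$ have rank $n\geq3$. Choose an orthogonal basis on which $q$ takes the values $\pm1$, and let $\mathbf G$ be the spin group of the resulting form over $\Q$. Since $k$ is real closed, $\mathbf G(k)$ is a double cover of the orientation-preserving subgroup of $G(V)$. Hence $H_j(V)$ is the direct limit, over the number fields $F\subset k$, of the groups $H_j(\mathbf G(F),\Q)^-$. The exponent denotes the part on which the reflection in a positive basis vector acts by $-1$.

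By Theorem \ref{BY} and van Est's theorem, $H^\bullet(\mathbf G(F),\R)$ is a tensor product, over the archimedean places $v$ of $F$, of the cohomology algebras of compact dual symmetric spaces. These algebras are as follows.
\begin{itemize}
\item If $v$ is complex, we get the cohomology of the compact group $\Spin(n)$. It is an exterior algebra on classes of degrees $3,7,\dots$, which are fixed by the reflection, and, when $n$ is even, on one more class $x_v$ of degree $n-1$. The class $x_v$ transgresses to the Euler class, and the reflection changes its sign.
\item If $v$ is real and $V$ is hyperbolic, we get the cohomology of $\SS^{n-1}$. Its generator $x_v$ is the hyperbolic volume class, and the reflection changes its sign.
\item If $v$ is real and $V$ is spherical, we get the cohomology of a point.
\end{itemize}

\begin{proposition}\label{gap}
For every space $V$ of rank $n$, one has $H_j(V)=0$ if $j<n-1$ or $j=n$. Moreover, if $n\geq3$, the classes $x_v$ span the dual of $H_{n-1}(\mathbf G(F),\R)^-$.
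\end{proposition}

\begin{proof}
Let $n\geq3$. The anti-invariant cohomology is spanned by the monomials that contain an odd number of classes $x_v$. Apart from the $x_v$ themselves, these have degree at least $\min(n+2,3n-3)>n$.

If $n=2$, the orientation-preserving subgroup of $G(V)$ is abelian, and a reflection acts on it by inversion. It therefore acts by $(-1)^j$ on the homology in degree $j$, and $H_j(V)=0$ for $j$ even. If $n=1$, the group $G(V)$ is finite.
\end{proof}

\subsection{Classes with vanishing Dehn invariants}

\begin{proposition}\label{kernel}
An element of $P(V)$ which is annihilated by all the $D_a$, $0<a<n$, belongs to the image of $\theta$.
\end{proposition}

\begin{proof}
Filter $B_\bullet(V)$ by the subcomplexes $B_{\leq r}(V)$. This gives a spectral sequence
$$E^1_{r,j}=H_j(G(V),B_r(V)\otimes\ori(V)),$$
and a filtration $F_1\subset\cdots\subset F_n=P(V)$. By Lemma \ref{flags}, $F_1$ is the image of $\theta$.

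A flag of length $r$ is the same thing as an orthogonal decomposition $V=V_1\oplus\cdots\oplus V_r$, in which $V_1$ is admissible. The orbits of $G(V)$ on these flags are indexed by the compositions $n=n_1+\cdots+n_r$, and the stabilizers are the products $\prod G(V_i)$. Therefore
$$E^1_{r,j}=\bigoplus_{n_1+\cdots+n_r=n}\ \bigoplus_{j_1+\cdots+j_r=j}H_{j_1}(V_1)\otimes\cdots\otimes H_{j_r}(V_r).$$
By Proposition \ref{gap}, in a non-zero summand each $j_i+1-n_i$ is either $0$ or at least $2$. The sum of these integers is $r+j-n$. So $E^1$ vanishes in total degrees $n-1$ and $n+1$, and
$$F_r/F_{r-1}=E^1_{r,n-r}.$$

The same discussion applies to the complex $B^{(a)}_\bullet$. Its $E^1$ term is the part of the above sum indexed by the compositions which have $a$ as a partial sum. On $E^1$, the map $\delta_a$ induces the projection onto this part.

Now let $x\in F_r$, with $r\geq2$, be annihilated by all the $D_a$. The image of $x$ in $E^1_{r,n-r}$ is annihilated by all these projections. Every composition of length $r$ has a partial sum strictly between $0$ and $n$. So this image is zero, and $x\in F_{r-1}$. By descending induction, $x\in F_1$.
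\end{proof}

\section{Regulators and the injectivity of the volume}\label{secReg}

If $V$ is hyperbolic, Lemma \ref{toP} gives a linear map $\vol:P(V)\to\cR^+$. If $V$ is spherical of even rank $n$, the ratio $\vol(\SS^{n-1})/\vol(\SS^{n-2})$ is a rational multiple of $\pi$. The volumes of suspensions then lie in $\pi\cR^+\subset\cJ$, and we get a linear map
$$\vb:P(V)\lra\cR^+/\cJ.$$
We keep the same notation for the $\Qb$-linear extensions of these maps.

\subsection{Volumes of homology classes}

Assume that $n=2m$. The half-spin representations $S^+$ and $S^-$ of $\mathbf G$ are defined over $\Qb$. The space $K_{2m-1}(\Qb)\otimes\Q$ is the quotient of $H_{2m-1}(\GL(\Qb),\Q)$ by the decomposable elements. Following \cite{Goncharov99}, we consider the map
$$\kappa=S^+_*-S^-_*:H_{n-1}(V)\lra K_{2m-1}(\Qb)\otimes\Q.$$

\begin{proposition}\label{volreg}
The map $\kappa$ is injective. Moreover there is a non-zero constant $C$, depending only on $m$ and on the type of $V$, with the following property.
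\begin{enumerate}
\item If $V$ is spherical, then $C$ is algebraic and $\vb(\theta(c))=C\,r_m(\kappa(c))$ in $\cR^+/\cJ$, for every $c\in H_{n-1}(V)$.
\item If $V$ is hyperbolic, then $C^{-1}\vol(\theta(c))$ is a representative of $r_m(\kappa(c))$, for every $c\in H_{n-1}(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $m=1$, then $H_1(V)$ is $\{z\in\Qb\mid |z|=1\}\otimes\Q$ or $k_{>0}\otimes\Q$. Up to sign, $\kappa$ is the inclusion into $\Qb^\times\otimes\Q$, the regulator is the logarithm, and the volume is $\arg z$ or $\log z$. We now assume that $m\geq2$.

The regulator $r_m$ is induced by Beilinson's Chern character class in $H^{2m-1}(\GL(\C),\C/(2\pi i)^m\Q)$. This class is additive under direct sums, and so it vanishes on decomposable elements. Write
$$\C/(2\pi i)^m\Q=i^{m-1}\R\ \oplus\ i^m\R/(2\pi i)^m\Q,$$
and let $r_m=r'_m+r''_m$ be the corresponding decomposition. The class which defines $r'_m$ is a non-zero multiple of Borel's continuous class (\cite{Burgos02}).

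Let $\pm t_1,\dots,\pm t_m$ be the weights of the standard representation of $\Spin(n)$. The character of $S^+-S^-$ is $\prod_j(e^{t_j/2}-e^{-t_j/2})$. So, in the cohomology of the classifying space,
\begin{equation}\label{Euler}
\ch_m(S^+)-\ch_m(S^-)=\pm\,(\text{Euler class}).
\end{equation}
It follows that $S^+-S^-$ pulls Borel's class back to a non-zero multiple of the class $x\in H^{n-1}_{\rm ct}(\Spin(n,\C),\R)$ that transgresses to the Euler class.

The restriction of $x$ to $\Spin(n-1,1)$ is a non-zero multiple of the volume class (see also \cite{Goncharov99}). Indeed, on the compact duals, $x$ is the pull-back of the fundamental class under the projection $\Spin(n)\to\SS^{n-1}$. The restriction is induced by the Cartan embedding $\SS^{n-1}\to\Spin(n)$. The composite of these two maps has degree $\pm2$, because $n$ is even.

Let $c\in H_{n-1}(\mathbf G(F),\Q)^-$. Let $v$ be a place of $F$ which carries a class $x_v$, and let $\tau:\Qb\to\C$ be an embedding that induces $v$. By the above, $r'_m(\tau\kappa(c))$ is a non-zero multiple of $\langle x_v,c\rangle$. Proposition \ref{gap} now shows that $\kappa$ is injective.

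\smallskip

\emph{Proof of} (2). The cocycle which assigns to $(g_1,\dots,g_n)$ the signed volume of the simplex $(g_1l,\dots,g_nl)$ represents the volume class. Taking for $\tau$ the inclusion, we get $\vol(\theta(c))=C\,r'_m(\kappa(c))$ with $C\neq0$. It remains to see that $r''_m(\kappa(c))=0$.

In signature $(2m-1,1)$, complex conjugation preserves the isomorphism class of each half-spin representation if $m$ is odd, and exchanges the two if $m$ is even. It therefore multiplies $\kappa(c)$ by $(-1)^{m-1}$. The regulator commutes with complex conjugation, which acts by $(-1)^m$ on the $\Q$-vector space $i^m\R/(2\pi i)^m\Q$. Hence $r''_m(\kappa(c))=0$.

\smallskip

\emph{Proof of} (1). The tuples of points of $X(V)\cap V$ in which any $n$ points or fewer are independent form a $G(V)$-resolution of $\Q$, which maps to $C_\bullet(V)$. Computing $\theta$ through this resolution, we write $\theta(c)$ as a rational combination $y$ of algebraic simplices. By the formula of Cheeger and Simons (\cite{CheegerSimons85}, Section 8; \cite{Dupont01}, Chapter 10), the class of $\vol(y)/\vol(\SS^{n-1})$ in $\R/\Q$ is, up to sign, the value on $c$ of the secondary class attached to the Euler class.

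For a representation of a compact Lie group $K$, the secondary classes of Cheeger--Simons agree with Beilinson's classes divided by $(2\pi i)^m$. We recall why (compare \cite{DHZ00}). Let $\mathcal H$ be the cohomology in degree $2m$ of the simplicial manifold $B_\bullet K$, with coefficients in the complex $\Q\to\mathcal C^\infty_\C$. Restriction to the discrete group $K^\delta$ maps $\mathcal H$ to $H^{2m-1}(K^\delta,\C/\Q)$. Both secondary classes come from elements of $\mathcal H$ that lift the given class in $H^{2m}(BK,\Q)$. For Beilinson's class, one truncates the Deligne complex. For the Cheeger--Simons class, one uses that the Chern--Weil cocycle on $B_\bullet K$ has no component of form degree $0$. Such a lift is unique, because the smooth cohomology of a compact group vanishes in positive degrees.

Apply this to $K=\Spin(n)$ and to (\ref{Euler}). Since $\vol(\SS^{n-1})$ is a rational multiple of $\pi^m$, we find that $\vol(y)$ is a representative of $r_m(\kappa(c))$ multiplied by a fixed element of $i^m\Q^\times$. This proves (1).
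\end{proof}

\begin{corollary}\label{primitive}
If $V$ is spherical of even rank, then $\vb\circ\theta$ is injective on $H_{n-1}(V)\otimes\Qb$. If $V$ is hyperbolic, of any rank, then $\vol\circ\,\theta$ is injective on $H_{n-1}(V)\otimes\Qb$.
\end{corollary}

\begin{proof}
In even rank, this follows from Proposition \ref{volreg} and Lemma \ref{reginj}. In rank $1$, it is clear.

Let $V$ be hyperbolic of odd rank $n\geq3$, and let $c\in H_{n-1}(\mathbf G(F),\Qb)^-$ have volume zero. This means that $\langle x_{v_0},c\rangle=0$, where $v_0$ is the place defined by the inclusion $F\subset\R$. Choose $\alpha\in F$ which is positive at $v_0$ and negative at the other real places. The field $F'=F(\sqrt\alpha)$ is contained in $k$, and all its real places lie above $v_0$. Since $n$ is odd, only real places carry a class $x_v$. So all the classes $x_v$ of $F'$ vanish on $c$. By Proposition \ref{gap}, the image of $c$ in the homology of $\mathbf G(F')$ is zero.
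\end{proof}

\subsection{Proof of the main theorem}

We treat the angles first, and then the faces.

\begin{proposition}\label{spherical}
If $V$ is spherical of even rank $n$, the map $\vb:P(V)\otimes\Qb\to\cR^+/\cJ$ is injective. Equivalently, the linear forms
$$\phi_g:P(V)\otimes\Qb\lra\Qb,\qquad[\sigma]\longmapsto\varepsilon(g\vol(\sigma)),$$
for $g\in\cG(\Qb)$, have no common non-trivial zero.
\end{proposition}

\begin{proof}
We argue by induction on $n$. Let $y$ be a $\Qb$-linear combination of algebraic simplices such that $\vol(y)\in\cJ$, and let $x$ be its class in $P(V)\otimes\Qb$.

For every $g$, the number $g\vol(y)$ lies in $\cJ$, and so does each of its homogeneous components. Let $a$ be even, with $0<a<n$. By Corollary \ref{homogeneous}, the component of degree $a/2$ is given by the terms of index $a$ in (\ref{formula}). Comparing with (\ref{Dehn}), we get
$$(\vb\otimes\phi_g)(D_ax)=0\qquad\text{for all }g\in\cG(\Qb).$$
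The induction hypothesis in rank $a$ shows that $(1\otimes\phi_g)(D_ax)=0$ for all $g$. The induction hypothesis in rank $n-a$ then shows that $D_ax=0$. When $a$ is odd, the target of $D_a$ is zero.

By Proposition \ref{kernel}, $x$ lies in the image of $H_{n-1}(V)\otimes\Qb$. By Corollary \ref{primitive}, $x=0$.
\end{proof}

\begin{proposition}\label{hyperbolic}
If $V$ is hyperbolic, the map $\vol:P(V)\otimes\Qb\to\C$ is injective.
\end{proposition}

\begin{proof}
We argue again by induction on the rank $n$. Let $x$ have volume zero, so that $g\vol(x)=0$ for every $g$. By Corollary \ref{homogeneous}, the terms of index $a$ in (\ref{formula}) are homogeneous of degree $\lfloor a/2\rfloor$. These degrees are distinct, since $a$ has a fixed parity. The constant $c$ occurs only when $n$ is even, and these degrees are then positive. Therefore
$$(\vol\otimes\,\phi_g)(D_ax)=0$$
for every $g$, whenever $0<a<n$ and $n-a$ is even. The induction hypothesis and Proposition \ref{spherical} give $D_ax=0$. When $n-a$ is odd, the target of $D_a$ is zero. We conclude by Proposition \ref{kernel} and Corollary \ref{primitive}.
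\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) For $\HH^d$, this follows from Proposition \ref{hyperbolic} and Lemma \ref{toP}.

For $\SS^d$, we use induction on $d$, starting from $\cP(\SS^0)=\Z$. Let $y$ be a $\Qb$-linear combination of algebraic simplices in $\SS^d$ with $\vol(y)=0$. Its class in $P(V)\otimes\Qb$ vanishes: by Proposition \ref{spherical} if $d$ is odd, and because $P(V)=0$ if $d$ is even. By Lemma \ref{toP}, its class in $\cP(\SS^d)\otimes\Qb$ is $\Sigma z$ for some $z\in\cP(\SS^{d-1})\otimes\Qb$. Then $\vol(z)=0$, and $z=0$ by induction.

(2) Suppose that $\vol(P)=\vol(P')$. By (1), we have $N[P]=N[P']$ in $\cP(X)$ for some $N\geq1$. The same equality then holds in the scissors congruence group of all polytopes of $X$, with arbitrary real vertices. By Zylev's cancellation theorem (\cite{Sah79}, Chapter 1), two finite families of polytopes with the same class in that group are scissors congruent. For $d\leq3$, that group has no torsion. This is classical for $d\leq2$, and follows from the work of Dupont, Sah and Suslin for $d=3$ (\cite{Dupont01}, Chapters 8--10). So we may then take $N=1$. The converse implication is clear.
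\end{proof}

\subsection{Proof of the consequences}\label{proofcons}

We follow the numbering of \ref{consequences}.

{\bf 1.} By local rigidity, a cocompact lattice in the isometry group of $\HH^d$, $d\geq3$, is conjugate to a subgroup of $G(V)$ (\cite{Raghunathan72}, Chapters VI and VII). Its Dirichlet domain centered at a point of $X(V)\cap V$ is an algebraic polytope. Any two fundamental polytopes of the lattice are scissors congruent. We may therefore apply Theorem \ref{main}, (2).

{\bf 2.} The unit normals to the facets of $\sigma$ have an algebraic Gram matrix, so $\sigma$ is congruent to an algebraic simplex. Suppose that $\beta=\vol(\sigma)/\vol(\SS^d)$ is algebraic. By Theorem \ref{main}, (1), we have $[\sigma]\otimes1=[\SS^d]\otimes\beta$ in $\cP(\SS^d)\otimes\Qb$. Since $[\SS^d]$ has infinite order, $\beta$ is rational. A positive multiple of $[\sigma]$ is then a multiple of $[\SS^d]$, and Zylev's theorem provides the dissection. The converse is clear.

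{\bf 3.} For a polytope $P$ in $\SS^{2m-1}$, the number $\frac{(m-1)!}{2}\vol(P)$ is the integral of $e^{-q}$ over the cone on $P$. It is therefore multiplicative under orthogonal joins. The map is injective in each degree by Theorem \ref{main}, (1). By Corollary \ref{homogeneous}, it sends the part of degree $m$ into $\cR^+_m$, and the sum of these spaces is direct.

{\bf 4.} If the two volumes differ, numerical integration with increasing precision eventually proves it. If they are equal, some relation $N[P]=N[P']$ follows from finitely many defining relations of $\cP(X)$. These defining relations can be enumerated, because the first-order theory of $k$ is decidable. Running the two searches in parallel gives the algorithm. \qed

\begin{thebibliography}{99}

\bibitem{BorelYang94} A. Borel and J. Yang, \emph{The rank conjecture for number fields}, Math. Res. Lett. \textbf{1} (1994), 689--699.

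\bibitem{Brown17} F. Brown, \emph{Notes on motivic periods}, Commun. Number Theory Phys. \textbf{11} (2017), 557--655.

\bibitem{Burgos02} J. I. Burgos Gil, \emph{The regulators of Beilinson and Borel}, CRM Monograph Series 15, Amer. Math. Soc., 2002.

\bibitem{CZ24} J. Campbell and I. Zakharevich, \emph{Hilbert's third problem and a conjecture of Goncharov}, Adv. Math. \textbf{451} (2024).

\bibitem{Cathelineau03} J.-L. Cathelineau, \emph{Scissors congruences and the bar and cobar constructions}, J. Pure Appl. Algebra \textbf{181} (2003), 141--179.

\bibitem{CheegerSimons85} J. Cheeger and J. Simons, \emph{Differential characters and geometric invariants}, in Geometry and topology, Lecture Notes in Math. 1167, Springer, 1985, 50--80.

\bibitem{Deligne71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem{DeligneGoncharov05} P. Deligne and A. B. Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005), 1--56.

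\bibitem{Dupont01} J. L. Dupont, \emph{Scissors congruences, group homology and characteristic classes}, Nankai Tracts in Mathematics 1, World Scientific, 2001.

\bibitem{DHZ00} J. L. Dupont, R. Hain and S. Zucker, \emph{Regulators and characteristic classes of flat bundles}, in The arithmetic and geometry of algebraic cycles, CRM Proc. Lecture Notes 24, Amer. Math. Soc., 2000, 47--92.

\bibitem{DupontSah82} J. L. Dupont and C.-H. Sah, \emph{Scissors congruences II}, J. Pure Appl. Algebra \textbf{25} (1982), 159--195.

\bibitem{Goel26} D. Goel, \emph{Grothendieck's (1966) period conjecture holds for mixed Tate motives over every number field}, preprint, Hexagon 2612.01575v1, 2026.

\bibitem{Goncharov99} A. B. Goncharov, \emph{Volumes of hyperbolic manifolds and mixed Tate motives}, J. Amer. Math. Soc. \textbf{12} (1999), 569--618.

\bibitem{Huber00} A. Huber, \emph{Realization of Voevodsky's motives}, J. Algebraic Geom. \textbf{9} (2000), 755--799; corrigendum, \textbf{13} (2004), 195--207.

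\bibitem{Neumann98} W. D. Neumann, \emph{Hilbert's 3rd problem and invariants of 3-manifolds}, in The Epstein birthday schrift, Geom. Topol. Monogr. 1, 1998, 383--411.

\bibitem{OpenAI26} OpenAI, \emph{Monodromy and algebraic relations among periods}, preprint, December 11, 2026.

\bibitem{Raghunathan72} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{Sah79} C.-H. Sah, \emph{Hilbert's third problem: scissors congruence}, Research Notes in Mathematics 33, Pitman, 1979.

\bibitem{Xiang26} L. Xiang, \emph{Joint algebraic independence of Gamma values, prime logarithms, odd zeta and even beta values}, arXiv:2612.21001, 2026.

\end{thebibliography}

\end{document}
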